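\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\Ad}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[The Dirichlet problem for operators having an arbitrary drift]{The Dirichlet problem for transversally independent elliptic operators having an arbitrary drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L=a_{ij}(x)\partial_i\partial_j+b_i(x)\partial_i$ be a real, uniformly elliptic operator on $\R^{n+1}$ whose coefficients do not depend on the last variable. We assume no divergence structure and no quantitative bound on the drift. We show that Dahlberg's scale invariant estimates for the Poisson kernel hold for $L$ and its adjoint if and only if three interior conditions are met: $L$ satisfies the Harnack inequality, the mean exit time from a ball of radius $r$ is of order $r^2$, and the invariant density is an $A_\infty$ weight. The Dirichlet problem is then solvable in $L^p$, for large $p$, above every Lipschitz graph. The proof does not use the Kato square root estimate. It applies to operators with a BMO anti-symmetric part and to operators in non-divergence form, in both cases with a drift of any size in $L^n(\Rn)$. Examples show that the Harnack inequality together with either one of the other two conditions is not enough.
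\end{abstract}

\maketitle

\section{Introduction and main results}

Dahlberg \cite{Da} proved that harmonic measure above a Lipschitz graph is absolutely continuous, with scale invariant estimates for the Poisson kernel. Flattening the graph produces an operator in $\R^{n+1}_+=\{(x,t):t>0\}$ whose coefficients depend on $x$ alone, and the examples of \cite{CFK} show that the theorem can fail when the coefficients vary in $t$. One is led to ask for which $t$-independent operators Dahlberg's theorem is true. For $\divg(A(x)\nabla)$ with $A$ real, bounded and elliptic it always is. Jerison and Kenig \cite{JK} treated symmetric matrices by a Rellich identity. The non-symmetric case was settled in the plane by Kenig, Koch, Pipher and Toro \cite{KKoPT}, and in all dimensions by Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP}, who used the solution of the Kato problem \cite{AHLMT}.

Much of the later work concerns drifts. A divergence-free drift in $BMO^{-1}$ can be written as a BMO anti-symmetric part of $A$. For such operators the Harnack inequality is due to Seregin, Silvestre, \v Sver\'ak and Zlato\v s \cite{SSSZ}, the boundary estimates to Li and Pipher \cite{LP}, and the Kato estimate to Escauriaza and Hofmann \cite{EH}. Hofmann, Li, Mayboroda and Pipher \cite{HLMP1} developed the $L^p$ theory of the square root and the square functions, and used it in \cite{HLMP2} to solve the Dirichlet problem. The regularity problem was solved recently in \cite{PPU}. Coefficients with an $A_2$ degeneracy are treated in \cite{HLM}, and lower order terms of small critical norm in \cite{BHLMP}. For drifts that depend on $t$ we refer to \cite{KP,AH,MP}.

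The $t$-independent results just listed give sufficient conditions, and their proofs need a bounded bilinear form. Here we give a necessary and sufficient condition, for operators that need not have such a form. Let $n\ge1$, $d=n+1$, $X=(x,t)$, and
\[
L=a(x):D^2+b(x)\cdot\nabla,\qquad a=a^{\intercal},\qquad \lambda_0I\le a\le\lambda_0^{-1}I .
\]
We assume qualitatively that $a$ and $b$ are bounded together with all their derivatives. \emph{No constant will depend on these bounds, or on the size of $b$.} In particular, the operators $\divg(A(x)\nabla)$ are included.

Let $L_0$ be the operator on $\Rn$ given by the action of $L$ on functions of $x$. Fix a positive solution $W$ on $\Rn$ of the formal adjoint equation of $L_0$. One exists by the local Harnack inequality and an exhaustion. Put $d\mu=W(x)\,dx\,dt$. The adjoint of $L$ with respect to $\mu$ is
\[
L^*=a:D^2+\big(2W^{-1}\divg(aW)-b\big)\cdot\nabla ,
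\]
an operator of the same kind with the same $W$. For $\divg(A\nabla)$ one takes $W=1$, and $L^*=\divg(A^{\intercal}\nabla)$. Consider the following conditions, in which $B\subset\R^d$ is any ball and $r$ is its radius.
\begin{itemize}
\item[(H)] If $u\ge0$ and $Lu=0$ in $2B$, then $\sup_Bu\le C\inf_Bu$.
\item[(E)] If $Lv=-1$ in $B$ and $v=0$ on $\partial B$, then $v\ge cr^2$ at the center of $B$.
\item[(W)] $W\in A_\infty(\Rn)$.
\end{itemize}
The function $v$ in (E) is the mean exit time of the diffusion generated by $L$. The upper bound $v\le Cr^2$ always holds, see \eqref{upper}.

Let $\omega^X$ be the elliptic measure of $\R^d_+$, let $k^X=d\omega^X/dx$, and set $K^X(z)=t^nk^X(x+tz)$. We say that $L$ satisfies \emph{Dahlberg's estimates} in $\R^d_+$ if there are $q>1$, $\gamma>0$ and $C$ such that, for all $X\in\R^d_+$,
\begin{equation}\tag{D}
\int_{\Rn}K^X=1,\qquad \int_{\Rn}\big((K^X)^q+|z|^\gamma K^X\big)\,dz+\int_{[-1,1]^n}|\log K^X|\,dz\le C .
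\end{equation}
Above or below a Lipschitz graph, (D) refers to the operator obtained by the change of variables $(x,t)\mapsto(x,\pm(t-\varphi(x)))$. We assume qualitatively that $\nabla\varphi$ has bounded derivatives of all orders. We prove the following.
\begin{enumerate}
\item $L$ and $L^*$ satisfy (D) in the upper and lower half-spaces if and only if (H), (E) and (W) hold. In that case (D) holds on both sides of every Lipschitz graph, and the Dirichlet problem is solvable there in $L^p$ for large $p$. (Theorem \ref{main})
\item Under (H), (E) and (W), solutions are close to solutions of constant coefficient equations, with errors that satisfy a square Carleson condition over locations and scales. (Theorem \ref{approx})
\item The three conditions hold for $a:D^2+b\cdot\nabla$ if $n\ge2$, and for $\divg(A\nabla)+b\cdot\nabla$ with a BMO anti-symmetric part if $n\ge3$, whenever $b\in L^n(\Rn)$. No smallness is needed. (Corollary \ref{drift})
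\item Neither (E) nor (W) follows from the other two conditions, even for $\Delta+b(x)\cdot\nabla$ in $\R^3$. (Theorem \ref{examples})
\end{enumerate}
All these statements are quantitative. Since (D) is preserved under weak limits of elliptic measures, it extends to arbitrary Lipschitz graphs and to rough coefficients by regularization. For non-divergence equations with measurable coefficients, the conclusion is to be understood for limits of the regularized problems. Note that the necessity in (1) uses both $L$ and $L^*$. We do not characterize the $L^p$ solvability for $L$ alone.

The main step is (2), proved in Section \ref{sec:approx}. It takes the place of the square root theory in \cite{HKMP,HLMP1,HLMP2}. At each point and scale we minimize the energy among almost harmonic functions with a prescribed average gradient. The dual of this minimum is monotone in the scale, and its increments control the failure of the minimizers to be affine and to have constant energy density. The quantity is modeled on the subadditive quantities of Armstrong, Kuusi and Mourrat \cite{AKM}. Homogenization has been applied to elliptic measure, for periodic structures, in \cite{DGMQ}. Section \ref{sec:dir} passes from (2) to (D) along the lines of \cite{KP,KKoPT,KKiPT}. The necessity, in Section \ref{sec:nec}, comes from a Rellich inequality for the product of the Poisson kernels of $L$ and $L^*$. Section \ref{sec:int} contains the interior estimates, and Section \ref{sec:app} the applications and examples.

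\section{Interior estimates}\label{sec:int}

Constants depend only on $n$, $\lambda_0$ and the constants in the conditions being assumed. The letter $\gamma$ denotes a small exponent, and $N$ a large one. We write $\Gamma(f,h)=a\nabla f\cdot\nabla h$ and $\Gamma(h)=\Gamma(h,h)$. Let $Z_s=(\bar Z_s,T_s)$ be the diffusion generated by $L$, and $\tau_\Omega$ its exit time from $\Omega$. Let $g_\Omega(X,Y)$ be the Green function with respect to $\mu$. It solves $Lu=0$ in $X$ and $L^*u=0$ in $Y$, off the diagonal.

Taking a triangular square root of $a$, we can write
\begin{equation}\label{split}
T_s=T_0+U_s+\mathfrak b(V_s),\qquad V_s\approx s .
\end{equation}
Here $\bar Z$, $U$ and $V$ are functionals of an $n$-dimensional Brownian motion $\mathcal B$, and $\mathfrak b$ is a Brownian motion independent of $\mathcal B$. Given $\mathcal B$, the variable $T_s$ is Gaussian with variance at least $cs$. So the process leaves a horizontal slab of thickness $r$ before time $Cr^2$ with probability at least $1/2$. By the Markov property the mean exit time from the slab is at most $Cr^2$. The same is true for $L^*$, and therefore
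\begin{equation}\label{upper}
\int g_B(X,Y)\,d\mu(Y)+\int g_B(Y,X)\,d\mu(Y)\le Cr^2 .
\end{equation}

\begin{lem}\label{basic}
Assume \textup{(H)}.
\begin{enumerate}
\item $L^*$ satisfies \textup{(H)}.
\item If $B'\subset B$ is a ball of radius $\eta r$, the process started in $B$ hits $\overline{B'}$ before leaving $2B$ with probability at least $c_\eta$.
\item $\osc_{\rho B}h\le C\rho^\gamma(\osc_Bh+r^2\sup_B|Lh|)$ for $0<\rho<1$.
\item If $Lu=0$ in $2B$, then $r\sup_B|\partial_tu|\le C\sup_{2B}|u|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The argument is in the spirit of \cite{Ba}. Let $v>0$ solve $L^*v=0$ in $2B$. Replace $v$ in $\frac74B\setminus\frac32B$ by the solution with boundary values $v$ on the inner sphere and $0$ on the outer one. This gives a supersolution. Hence $v(Y)=\int g(X,Y)\,d\sigma_v(X)$ for $Y\in B$, where $g=g_{\frac74B}$ and $\sigma_v\ge0$ is a measure on $\partial(\frac32B)$. By (H) in the variable $X$, we get $v(Y)\approx g(X_0,Y)\|\sigma_v\|$ for a fixed $X_0$ on this sphere. Dividing by the same relation for the solution $1$ shows that $v\approx\|\sigma_v\|/\|\sigma_1\|$ on $B$.

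(2) Let $Y$ be the center of $B'$, let $X\in B\setminus B'$, and let $p$ be the probability in question. Then $g_{2B}(X,Y)\le p\sup_{\partial B'}g_{2B}(\cdot,Y)\le C_\eta\,p\,g_{2B}(X,Y)$, by a Harnack chain.

(3) This is the usual iteration of (H), with \eqref{upper} for the inhomogeneous term.

(4) Since $\partial_tu$ is a solution, (3) and a difference quotient give, for every ball $B'$ and small $\rho$,
\[
r(B')\sup_{B'}|\partial_tu|\le C\rho^\gamma r(B')\sup_{2B'}|\partial_tu|+C\rho^{-1}\sup_{2B'}|u| .
\]
The first term on the right is absorbed in the standard way.
\end{proof}

By iterating (2), the process follows any given chain of a bounded number of comparable balls with probability bounded below. We call this the \emph{hitting estimate}.

\begin{lem}\label{green}
Assume \textup{(H)} and \textup{(E)}. Then $\mu$ is doubling, $L^*$ satisfies \textup{(E)}, and
\begin{equation}\label{gbound}
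g_{4B}(X,Y)\approx r^2/\mu(B)\qquad\text{for }X\in\partial(2B),\ Y\in B .
\end{equation}
Moreover, for smooth $h$,
\begin{align}
\osc_Bh&\le Cr\Big(\fint_{2B}\Gamma(h)\,d\mu\Big)^{1/2}+Cr^2\sup_{2B}|Lh|,\label{poinc}\\
r\Big(\fint_B\Gamma(h)\,d\mu\Big)^{1/2}&\le C\osc_{4B}h+Cr^2\sup_{4B}|Lh| .\label{cacc}
\end{align}
\end{lem}

\begin{proof}
By (H) in each variable, all the values in \eqref{gbound} are comparable to one number $g_0$. By \eqref{upper}, $g_0\mu(B)\le Cr^2$. The process started at $X$ hits $\frac14\overline B$ with probability at least $c$, and by (E) it then spends a mean time at least $cr^2$ in $\frac12B$. Thus $g_0\mu(\frac12B)\ge cr^2$. This gives doubling and \eqref{gbound}. Integrating $g_{4B}(\cdot,Y)$ over $2B\setminus\frac32B$ gives (E) for $L^*$.

To prove \eqref{poinc}, let $X,X'\in B$ and $\tau=\tau_{2B}$. By (H), the exit distribution from $X'$ is at most $C$ times that from $X$. It\^o's formula and \eqref{upper} then give
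\begin{align*}
|h(X')-h(X)|&\le C\,\E^X|h(Z_\tau)-h(X)|+Cr^2\sup_{2B}|Lh|\\
&\le C\Big(\int g_{2B}(X,Y)\Gamma(h)(Y)\,d\mu(Y)\Big)^{1/2}+Cr^2\sup_{2B}|Lh| .
\end{align*}
So the last expression bounds $\osc_Bh$ for every $X\in B$. Square it, average in $X\in B$ with respect to $\mu$, and use \eqref{upper}. For \eqref{cacc}, subtract a constant from $h$, integrate $L(h^2)=2\Gamma(h)+2hLh$ against $g_{4B}(X,\cdot)\,d\mu$, and use \eqref{gbound}.
\end{proof}

We have $\E^X\tau_B\le s+\Prob^X(\tau_B>s)\sup_Y\E^Y\tau_B$. So (E) and \eqref{upper} imply $\Prob^X(\tau_{B(X,r)}>cr^2)\ge c$. By the strong Markov property,
\begin{equation}\label{tail}
\E^X\exp\big(-\tau_{B(X,kr)}/r^2\big)\le e^{-ck},\qquad k=1,2,\dots .
\end{equation}
Let $\mathbf e$ be an independent exponential time of mean $r^2$, and define $F_r(X)=\E^XZ_{\mathbf e}$. That is, $F_r=(1-r^2L)^{-1}\id$. By \eqref{tail},
\begin{equation}\label{Fr}
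|F_r-\id|\le Cr,\qquad |LF_r|=r^{-2}|F_r-\id|\le C/r .
\end{equation}
The map $F_r-\id$ is smooth and does not depend on $t$.

\section{Approximation by constant coefficient operators}\label{sec:approx}

Throughout this section (H), (E) and (W) are in force, and $r,\rho,s$ are powers of $2$.

\subsection{Averages and Carleson families}
Put $\langle z\rangle=(1+|z|^2)^{1/2}$, and let $\theta(z)=c_ne^{-\langle z\rangle}$ have integral $1$ on $\Rn$. Set $\theta_r=r^{-n}\theta(\cdot/r)$ and
\[
\theta_{r,\rho}=\theta_r*\theta_{r/2}*\dots*\theta_{2\rho}\quad(\rho<r),\qquad \phi_r=\theta_r*\theta_{r/2}*\theta_{r/4}*\cdots .
\]
Let $\theta_{r,r}$ be the Dirac mass. We have $r|\nabla\theta_r|\le\theta_r$, and the factors after the first have a bounded exponential moment of order $1/r$. Hence
\[
\theta_{r,\rho}\approx\phi_r\approx\theta_r\quad(\rho<r),\qquad r|\nabla\phi_r|\le\phi_r,\qquad \phi_r=\theta_{r,\rho}*\phi_\rho .
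\]
Let $W_r=\phi_r*W$. By doubling, $W_r(x)\approx\fint_{B(x,r)}W$.

A family of functions $e_r\ge0$ on $\Rn$ is called \emph{Carleson} if $\sum_{r\le\rho}\int_{B(x,\rho)}e_r\le C\rho^n$ for all $x$ and $\rho$. By a covering argument and Lemma \ref{weights}, this is equivalent to each of the conditions
\begin{equation}\label{carl}
\sum_{r\le\rho}\theta_{2\rho,r}*e_r\le C,\qquad\quad \sum_{r\le\rho}\theta_{2\rho,r}*(e_rW_r)\le CW_\rho .
\end{equation}
We shall verify the first one by means of the identity
\begin{equation}\label{tele}
\sum_{s\le r\le\rho}\theta_{2\rho,r}*(\theta_r*f_{r/2}-f_r)=\theta_{2\rho,s/2}*f_{s/2}-\theta_{2\rho}*f_\rho .
\end{equation}

When $x$ and $r$ are fixed, we write
\[
[f]=\int\theta_r(x-y)f(y)\,dy .
\]
A prime marks a quantity evaluated at $(y,r/2)$ in place of $(x,r)$. Let $\nu(y)=W_{r/2}(y)/W_r(x)$. Then $[\nu]=1$, and doubling gives $\nu+\nu^{-1}\le C\langle(x-y)/r\rangle^N$. The next lemma is a variant of an estimate in \cite{FKP}.

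\begin{lem}\label{sigma}
The family $\sigma_r(x)^2=[(\nu-\nu^{-1})^2]$ is bounded and Carleson.
\end{lem}

\begin{proof}
Let $e_r=-[\log\nu]$, so that $0\le e_r\le C$. Apply \eqref{tele} with $f_r=-\log W_r$. By Jensen's inequality the sum is at most $\log W_{2\rho}-\phi_{2\rho}*\log W$, which is bounded by Lemma \ref{weights}. So $e_r$ is Carleson. By Pinsker's inequality,
\[
r|\nabla\log W_r|\le[|\nu-1|]\le(2e_r)^{1/2}.
\]
With $l=\log W_{r/2}$ we have $\log\nu=l-[l]-e_r$. Also $|\nu-\nu^{-1}|\le C\langle z\rangle^N|\log\nu|$ at $y=x-rz$. Therefore
\[
\sigma_r(x)^2\le Ce_r(x)+C\int\theta(z)\langle z\rangle^{2N+2}\int_0^1e_{r/2}(x-urz)\,du\,dz .
\]
For fixed $z$ and $u$, the shifted family is Carleson with constant $C\langle z\rangle^n$.
\end{proof}

\subsection{Almost harmonic coordinates}
Fix a large $R$, on which no estimate will depend, and consider only scales $r\le R$. Let $\eps_0$ be a small constant, chosen below. Let $\Ad_r$ be the finite dimensional space of sequences $c=(c_\rho)_{r\le\rho\le R}$ with $c_\rho\in\R^d$. Then $\Ad_r\subset\Ad_{r/2}$. For $c\in\Ad_r$ set
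\[
h_c=\sum_\rho c_\rho\cdot F_{\eps_0\rho},\qquad \pi_r(c)=\sum_\rho\frac r\rho\,|c_\rho|^2 .
\]
The functions $\nabla h_c$ and $Lh_c$ depend only on $x$, and $\partial_th_c$ is constant. By \eqref{Fr},
\begin{equation}\label{Lh}
r|Lh_c|\le C\pi_r(c)^{1/2}.
\end{equation}
Define a positive definite quadratic form and a linear map on $\Ad_r$ by
\[
\En_r(x;c)=\phi_r*(\Gamma(h_c)W)(x)+\pi_r(c)W_r(x),\qquad D_r(x)c=\phi_r*\nabla h_c(x)\in\R^d ,
\]
and put $\|c\|_{x,r}^2=\En_r(x;c)/W_r(x)$. Since $\pi_{r/2}=\pi_r/2$ on $\Ad_r$,
\begin{equation}\label{add}
\En_r(x;c)=[\En'(c)]+\tfrac12\pi_r(c)W_r(x),\qquad D_r(x)c=[D'c].
\end{equation}

\begin{lem}\label{osc}
Let $c\in\Ad_r$. For all $t$ and $K\ge1$ we have $\osc_{B((x,t),Kr)}h_c\le C_Kr\|c\|_{x,r}$. Moreover,
\[
r^{-1}\int\phi_r(x-z)\,|h_c(z,0)-h_c(x,0)|\,dz+|D_r(x)c|\le C\|c\|_{x,r}.
\]
\end{lem}

\begin{proof}
By \eqref{poinc} and \eqref{Lh}, $\osc_{B((y,t),r)}h_c\le Cr\|c\|_{y,r}$. With $u=(y-x)/r$, the bound $r|\nabla\phi_r|\le\phi_r$ and doubling give $\|c\|_{y,r}\le C\langle u\rangle^Ne^{|u|/2}\|c\|_{x,r}$. Summing along segments gives the first claim. It also gives the bound for the integral, because $\phi_1\approx e^{-|u|}$. The constant $\partial_th_c$ is controlled by the oscillation. For the other components of $D_rc$, integrate by parts.
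\end{proof}

Define a symmetric $d\times d$ matrix $J_r(x)$ by
\[
q\cdot J_r(x)q=\max_{c\in\Ad_r}\big(2q\cdot D_r(x)c-\En_r(x;c)\big).
\]
Lemma \ref{osc} gives $W_rJ_r\le C$. For a lower bound, take $c$ whose only nonzero entry is $c_r=\xi$. By \eqref{Fr}, $|D_rc-\xi|\le C\eps_0|\xi|$, with $C$ independent of $\eps_0$. We fix $\eps_0$ so that this is at most $|\xi|/2$. By \eqref{cacc} and \eqref{Fr}, $\En_r(x;c)\le CW_r|\xi|^2$. Choosing $\xi$ to be a small multiple of $q/W_r$, we see that
\[
P_r=W_rJ_r\qquad\text{and}\qquad M_r=P_r^{-1}
\]
are bounded and uniformly elliptic.

Let $c_{x,r}(\xi)$ minimize $\En_r(x;\cdot)$ subject to $D_r(x)c=\xi$. It is linear in $\xi$, and by linear algebra
\begin{gather}
\En_r(x;c_{x,r}(\xi))=W_r\,\xi\cdot M_r\xi,\label{min}\\
2q\cdot D_rc-\En_r(x;c)=q\cdot J_rq-\En_r\big(x;c-c_{x,r}(J_rq)\big).\notag
\end{gather}
Apply the second identity at $(y,r/2)$ to $c=c_{x,r}(J_rq)$, average in $y$, and use \eqref{add}. We obtain the basic monotonicity formula
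\begin{equation}\label{defect}
q\cdot([J']-J_r)q=\big[\En'\big(c-c'(J'q)\big)\big]+\tfrac12\pi_r(c)W_r\ \ge0 .
\end{equation}
Put
\[
\Delta_r=W_r\tr([J']-J_r),\qquad v_r^2=[|P'-P_r|^2],\qquad \delta_r^2=\Delta_r+v_r^2+\sigma_r^2 ,
\]
where $|\cdot|$ is the Hilbert--Schmidt norm.

\begin{lem}\label{step}
The family $\delta_r^2$ is bounded and Carleson. If $c=c_{x,r}(e_i)$ and $c'=c_{y,r/2}(e_i)$, where $e_i$ is a coordinate vector, then
\begin{gather}
[\En'(c-c')]\le C\delta_r^2W_r,\qquad \pi_r(c)\le C\delta_r^2,\label{step1}\\
[|M'-M_r|^2]\le C\delta_r^2,\qquad [|W'M'-W_rM_r|]\le C\delta_rW_r .\label{step2}
\end{gather}
\end{lem}

\begin{proof}
We have
\begin{equation}\label{JP}
W_r(J'-J_r)=(P'-P_r)+P'(\nu^{-1}-1).
\end{equation}
Note that $|\nu-1|+|\nu^{-1}-1|=|\nu-\nu^{-1}|$ and $[\nu^{-1}-1]=[\nu(\nu^{-1}-1)^2]\le\sigma_r^2$. Averaging \eqref{JP} therefore gives
\[
[P'-P_r]=W_r([J']-J_r)+O(v_r\sigma_r+\sigma_r^2).
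\]
Since $P_r$ is elliptic and $[J']-J_r\ge0$,
\[
[|P'|^2]-|P_r|^2=v_r^2+2\tr\big(P_r[P'-P_r]\big)\ge\tfrac12v_r^2+C^{-1}\Delta_r-C\sigma_r^2 .
\]
The Carleson property follows from \eqref{tele} with the bounded functions $f_r=|P_r|^2$, and Lemma \ref{sigma}. Boundedness is clear from \eqref{JP}.

Take $q=J_r^{-1}e_i$ in \eqref{defect}, so that $|q|\approx W_r$. This bounds $\pi_r(c)$ by $C\Delta_r$, and $[\En'(c-c'(J'q))]$ by $C\Delta_rW_r$. By \eqref{min} and \eqref{JP},
\[
\big[\En'\big(c'(J'q-e_i)\big)\big]\le CW_r\big[\nu|P'-P_r|^2+\nu(\nu^{-1}-1)^2\big]\le CW_r(v_r^2+v_r\sigma_r+\sigma_r^2).
\]
This proves \eqref{step1}. Finally, \eqref{step2} follows from $|M'-M_r|\le C|P'-P_r|$ and $W'=\nu W_r$.
\end{proof}

Let $h_{x,r}:\R^d\to\R^d$ have components $h_{c_{x,r}(e_i)}$ plus constants. Its averaged differential at $x$ is $I$, so $w_{x,r}=h_{x,r}-\id$ does not depend on $t$. We choose the constants so that $\phi_r*w_{x,r}(x)=0$. Let $\Gamma(h_{x,r})$ denote the matrix with entries $\Gamma(h^i_{x,r},h^j_{x,r})$.

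We next show that $h_{x,r}$ is close to the identity, and that $\Gamma(h_{x,r})W$ is weakly close to a constant. With $\gamma$ as in Lemma \ref{basic}, set
\begin{align*}
\beta_r(x)&=r^{-1}\phi_r*|w_{x,r}|(x),\\
A_{r,\rho}(x)&=\int\theta_{r,\rho}(x-y)\,\big|\phi_\rho*(\Gamma(h_{x,r})W)(y)-W_r(x)M_r(x)\big|\,dy,\\
\alpha_r(x)&=W_r(x)^{-1}\sum_{\rho\le r}(\rho/r)^\gamma A_{r,\rho}(x).
\end{align*}

\begin{lem}\label{alphabeta}
The families $\alpha_r^2$ and $\beta_r^2$ are bounded and Carleson. If $\zeta$ is supported in $B(x,Kr)\subset\Rn$ and $|\zeta(z)-\zeta(z')|\le(|z-z'|/r)^\gamma$, then
\begin{equation}\label{test}
\Big|\int\zeta(z)\big(\Gamma(h_{x,r})(z)W(z)-W_r(x)M_r(x)\big)\,dz\Big|\le C_K\,r^nW_r(x)\,\alpha_r(x).
\end{equation}
\end{lem}

\begin{proof}
\underline{The numbers $\beta_r$.} They are bounded by Lemma \ref{osc} and \eqref{min}. We argue with one component of $w=w_{x,r}$, and take $c,c'$ as in Lemma \ref{step}. Let $m=\phi_{r/2}*w$. Then $[m]=0$, $m(y)=\phi_{r/2}*(w-w')(y)$ and $\nabla m(y)=D'(c-c')$. Also $w-w'$ differs from $h_{c-c'}$ by a constant. By Lemma \ref{osc},
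\[
\phi_{r/2}*|w-w'-m(y)|(y)+r|\nabla m(y)|\le Cr\|c-c'\|_{y,r/2}.
\]
By Lemma \ref{exp}, $[|m|]\le Cr[|\nabla m|]$. By \eqref{step1},
\[
[\|c-c'\|_{y,r/2}]\le\big([\En'(c-c')]/W_r\big)^{1/2}[\nu^{-1}]^{1/2}\le C\delta_r .
\]
Since $\phi_r=\theta_r*\phi_{r/2}$, we get $\beta_r\le\frac12[\beta']+C\delta_r$. Iteration and Jensen's inequality give
\[
\beta_r^2\le C\sum_{s\le r}(s/r)\,\theta_{r,s}*\delta_s^2 .
\]
As $\theta_{2\rho,r}*\theta_{r,s}=\theta_{2\rho,s}$, the first condition in \eqref{carl} follows.

\underline{The numbers $\alpha_r$.} By \eqref{min}, \eqref{step1} and polarization, $A_{r,r}\le C\delta_rW_r$. For $\rho<r$ we use $\theta_{r,\rho}=\theta_r*\theta_{r/2,\rho}$ and $\theta_{r/2,\rho}*\phi_\rho=\phi_{r/2}$ to get
\[
A_{r,\rho}\le[A_{r/2,\rho}]+\big[\phi_{r/2}*\big(|\Gamma(h_{x,r})-\Gamma(h')|W\big)(y)\big]+[|W'M'-W_rM_r|].
\]
We have $[\En'(c)]+[\En'(c')]\le CW_r$. So, by the Cauchy--Schwarz inequality and Lemma \ref{step}, the last two terms are at most $C\delta_rW_r$. Hence $A_{r,\rho}\le C\sum_{\rho\le s\le r}\theta_{r,s}*(\delta_sW_s)$. Since $\theta_{r,s}*W_s=W_r$, Jensen's inequality yields
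\[
\alpha_r^2W_r\le C\sum_{s\le r}(s/r)^\gamma\,\theta_{r,s}*(\delta_s^2W_s).
\]
Thus $\alpha_r\le C$, and the second condition in \eqref{carl} passes from $\delta^2$ to $\alpha^2$.

\underline{Proof of \eqref{test}.} Write
\[
\zeta=\phi_{r/2}*\zeta+\sum_{\rho\le r/4}\phi_\rho*(\zeta-\theta_{2\rho}*\zeta).
\]
We have $|\zeta(y)|\le C_Kr^n\theta_{r,r/2}(x-y)$. For $\rho\le r/4$, the support and regularity of $\zeta$ give
\[
|\zeta(y)-\zeta(y-2\rho z)|\le C_K(\rho|z|/r)^\gamma e^{|z|/2}e^{-|x-y|/r}.
\]
Hence $|\zeta-\theta_{2\rho}*\zeta|(y)\le C_K(\rho/r)^\gamma r^n\theta_{r,\rho}(x-y)$. Moving the even kernels $\phi_\rho$ to the other factor proves \eqref{test}.
\end{proof}

\subsection{The approximation theorem}

\begin{thm}\label{approx}
Assume \textup{(H)}, \textup{(E)} and \textup{(W)}. To each dyadic cube $Q\subset\Rn$ one can assign a symmetric matrix $C^{-1}I\le M_Q\le CI$ and a number $0\le\eps_Q\le C$ with the following properties.
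\begin{enumerate}
\item $\sum_{Q\subset Q_0}\eps_Q^2|Q|\le C|Q_0|$ for every dyadic $Q_0$.
\item $|M_Q-M_{Q'}|\le C(\eps_Q+\eps_{Q'})$ if $Q$ and $Q'$ touch and $\frac12\le\ell(Q)/\ell(Q')\le2$.
\item Let $r=\ell(Q)$, $K\ge1$, and let $B\subset\R^d$ be a ball of radius $Kr$ with center in $Q\times\R$. If $L^*u=0$ in $4B$ and $\psi\in C_0^\infty(B)$, then
\[
\Big|\int u\,M_Q:D^2\psi\,dX\Big|\le C_K\,\eps_Q\,r^{d-2}\osc_{4B}u\ \sum_{j=1}^3r^j\|D^j\psi\|_\infty .
\]
\end{enumerate}
\end{thm}

\begin{proof}
It suffices to treat cubes with $\ell(Q)\le R$, and then let $R\to\infty$ along a diagonal subsequence. For $r=\ell(Q)$ put $\eps_Q^2=\fint_Q(\delta_r+\alpha_r+\beta_r)^2$. Choose $x\in Q$ at which $\delta_r+\alpha_r+\beta_r\le\eps_Q$, and put $M_Q=M_r(x)$. Then (1) holds by Lemmas \ref{step} and \ref{alphabeta}.

By \eqref{step2}, $\fint_S|M_r(y)-M_{r/2}(z)|\,dz\le C\delta_r(y)$ for every cube $S$ of side $r/2$ within distance $Cr$ of $y$. Hence $|M_r(y)-M_r(y')|\le C(\delta_r(y)+\delta_r(y'))$ when $|y-y'|\le Cr$. The second inequality gives (2) for cubes of equal size. If $\ell(Q')=r/2$, use the first with $S=Q'$ and the second at scale $r/2$.

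For (3) we may assume $r=1$, and normalize $\sum_j\|D^j\psi\|_\infty=1$ and $|u|\le\osc_{4B}u=1$. Let $h=h_{x,1}=\id+w$. By Lemmas \ref{basic} and \ref{osc} and \eqref{Lh}, both $u$ and $w$ have $C^\gamma$ norm at most $C_K$ on $3B$. Also $\int_{4B}|w|\le C_K\eps_Q$. If $\eps_Q\ge c_K$ there is nothing to prove. Otherwise these two bounds give $|w|\le1/2$ on $2B$, so the restriction of $\psi\circ h$ to $2B$ has compact support. Testing $L^*u=0$ with it, we get
\[
0=\int_{2B}u\,\Big(\Gamma(h):(D^2\psi)(h)+Lh\cdot(\nabla\psi)(h)\Big)W\,dX .
\]
By \eqref{Lh} and \eqref{step1}, the term with $Lh$ is at most $C_K\eps_QW_1(x)$. In the other term apply \eqref{test}, for each fixed $t$, to the entries of $u\,(D^2\psi)(h)$. This gives
\[
\Big|\int_{2B}u\,M_Q:(D^2\psi)(h)\,dX\Big|\le C_K\eps_Q .
\]
Replacing $h$ by $\id$ costs at most $C\int_{2B}|w|\le C_K\eps_Q$.
\end{proof}

\section{The Dirichlet problem}\label{sec:dir}

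\subsection{A square function estimate}
For a function $u$ on $\R^d_+$ let $O(X)=\osc_{B(X,t/4)}u$.

\begin{prop}\label{cme}
Assume \textup{(H)}, \textup{(E)} and \textup{(W)}. If $Lu=0$ and $|u|\le1$ in $\R^d_+$, then for every cube $Q_0\subset\Rn$,
\[
\int_0^{\ell(Q_0)}\int_{Q_0}O(x,t)^2\,\frac{dx\,dt}t\le C|Q_0| .
\]
\end{prop}

\begin{proof}
We may assume that $Q_0$ is the unit cube centered at $0$. By Lemmas \ref{basic} and \ref{green}, Theorem \ref{approx} applies with $L$ and $L^*$ exchanged. Let $\kappa$ be a small power of $2$. Divide each slab $2^k\le t<2^{k+1}$ into dyadic cubes $I$ of side $\kappa2^k$. Let $M_I$ and $\eps_I$ be the quantities attached to the projection of $I$ on $\Rn$. For $X\in I$ let $\eps(X)$ be the largest $\eps_{I'}$ among the cubes $I'$ touching $I$, including $I$.

\underline{Step 1: a smooth approximate solution.} Fix a radial $\eta\in C_0^\infty(B(0,1))$, $\eta\ge0$, of integral $1$. Put
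\[
\eta_{M,\ell}(Y)=\ell^{-d}(\det M)^{-1/2}\eta(M^{-1/2}Y/\ell),\qquad u_I=\eta_{M_I,\ell(I)}*u .
\]
Write $\ell=\ell(I)$. Let $o_I$ be the oscillation of $u$ on the ball of radius $4K\ell$ concentric with $I$, where $K$ is large and independent of $\kappa$. By Theorem \ref{approx}(3),
\[
|M_I:D^2u_I|\le C\eps\,o_I\ell^{-2}\quad\text{on }I .
\]
Suppose that $I'$ touches $I$, and let $\ell'=\ell(I')$. By Newton's theorem for radial masses, $\eta_{M_I,\ell}-\eta_{M_I,\ell'}=M_I:D^2\psi$ with $\psi\in C_0^\infty(B(0,C\ell))$. The kernel $\eta_{M_I,\ell'}-\eta_{M_{I'},\ell'}$ has mean zero and is of relative size $|M_I-M_{I'}|$, as are its derivatives. So parts (2) and (3) of the theorem give
\[
|D^j(u_I-u_{I'})|\le C\eps\,o_I\ell^{-j}\quad\text{on }I,\qquad j=0,1,2 .
\]
Take a Whitney partition of unity $\chi_I$, and set
\[
\tilde u=\sum\chi_Iu_I,\qquad m=\sum\chi_IM_I/(M_I)_{dd}.
\]
Then $m$ is uniformly elliptic, $m_{dd}=1$, $|\tilde u|\le1$, and $|\tilde u-u|\le o_I$ on $I$. Moreover,
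\begin{equation}\label{tilde}
t|\nabla m|\le C_\kappa\eps,\qquad t|\nabla\tilde u|\le C_\kappa O,\qquad t^2|m:D^2\tilde u|\le C_\kappa\eps\,O .
\end{equation}

\underline{Step 2: integration by parts.} For $0<\tau<1$ let $\Psi(X)=\frac t{t+\tau}(1+|X|^2)^{-d}$. Put $S=\iint O^2\Psi\,dX/t$, which is finite. Uniformly in $\tau$,
\[
\iint\big(|\nabla\Psi|+t|D^2\Psi|\big)\,dX\le C,\qquad \iint\eps^2\Psi\,\frac{dX}t\le C_\kappa ,
\]
the latter by Theorem \ref{approx}(1). Multiply
\[
2m\nabla\tilde u\cdot\nabla\tilde u=m:D^2(\tilde u^2)-2\tilde u\,m:D^2\tilde u
\]
by $t\Psi$ and integrate. In each term $m_{ij}\partial_i\partial_j(\tilde u^2)$ that has a horizontal index, integrate by parts once in that direction. In the term $\partial_t^2(\tilde u^2)$ integrate by parts twice. There are no boundary terms, and \eqref{tilde} gives
\begin{equation}\label{ibp}
\iint t|\nabla\tilde u|^2\Psi\,dX\le C_\kappa+C_\kappa\iint\eps\,O\,\Psi\,\frac{dX}t\le C_\kappa(1+S^{1/2}).
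\end{equation}

\underline{Step 3: return to $u$.} For $Y\in B(X,t/4)$, H\"older continuity shows that $u(Y)$ differs from the mean of $\tilde u$ on $B(Y,\kappa t)$ by at most $C\kappa^\gamma\osc_{B(X,t/2)}u$. By a chain of balls, $(\osc_{B(X,t/2)}u)^2\le C\fint_{B(X,3t/4)}O^2$. With the Poincar\'e inequality this gives
\[
O(X)^2\le C_\kappa t^2\fint_{B(X,t/3)}|\nabla\tilde u|^2+C\kappa^{2\gamma}\fint_{B(X,3t/4)}O^2 ,
\]
where $C$ does not depend on $\kappa$. The weight $\Psi/t$ is comparable to a constant on these balls. So Fubini's theorem and \eqref{ibp} yield $S\le C_\kappa(1+S^{1/2})+C\kappa^{2\gamma}S$. Fix $\kappa$ small to obtain $S\le C$, and let $\tau\to0$.
\end{proof}

\subsection{Elliptic measure}
For a cube $Q\subset\Rn$ with center $x_Q$ let $X_Q=(x_Q,\ell(Q))$.

\begin{lem}\label{bdry}
Assume \textup{(H)}, and stop the process when it hits $\{t=0\}$.
\begin{enumerate}
\item An annulus centered on $\{t=0\}$, whose radii have ratio $A$, is crossed in either direction with probability at most $CA^{-\gamma}$.
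\item If $E\subset Q\setminus\frac12Q$ and $t\le\ell(Q)$, then $\omega^{(x_Q,t)}(E)\le C(t/\ell(Q))^\gamma\omega^{X_Q}(E)$.
\item If $E\subset Q$ and $X$ has height at least $\ell(Q)$, then $\omega^X(E)\approx\omega^{X_Q}(E)\,\omega^X(Q)$.
\end{enumerate}
\end{lem}

\begin{proof}
By the hitting estimate, the process is stopped in each dyadic annulus with probability at least $c$. This proves (1). In particular $\omega^X(\Rn)=1$, and $\omega^{X_Q}(Q)\ge c$ by (H). Part (2) follows from (1) and Lemma \ref{cfms}.

For (3) we use the box argument of \cite{BB}. Let $\ell(Q)=1$ and $u(X)=\omega^X(E)/\omega^{X_Q}(E)$. Let $v(X)$ be the probability of hitting $\overline B(X_Q,1/4)$. We claim that $u\approx v$ at heights $t\ge1$. Applying the claim to $E$ and to $Q$ then gives (3).

The bound $u\ge cv$ follows from (H). For the converse let $\Sigma=\partial(4Q)\subset\Rn$, and
\[
D_j=\{\dist(x,\Sigma)\le1/(2j),\ 2^{-j}\le t\le1\},\qquad m_j=\sup_{D_j}u/v .
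\]
By Lemma \ref{cfms}, $u\le C$ on $\{\dist(x,\Sigma)\le1/2,\ 0<t\le1\}$. By the hitting estimate, $v\ge c2^{-jN}$ on $D_j$. Start the process in $D_{j+1}\setminus D_j$, and run it until it leaves $\{\dist(x,\Sigma)<1/(2j),\ 0<t<2^{-j}\}$. On the top of this set $u\le m_jv$, and on the bottom $u=0$. By the hitting estimate the sides are reached with probability at most $C\exp(-c2^j/j^2)$. Since $v$ is a supersolution,
\[
m_{j+1}\le m_j+C2^{jN}\exp(-c2^j/j^2).
\]
So $u\le Cv$ on the sides of the box $4Q\times(0,1)$. The same holds on its top, by (H) and the hitting estimate. It then holds outside the box, by the strong Markov property.
\end{proof}

Let $N_*u(x)=\sup_{|y-x|<t}|u(y,t)|$.

\begin{thm}\label{suff}
Assume \textup{(H)}, \textup{(E)} and \textup{(W)}. Then $L$ satisfies \textup{(D)} in $\R^d_+$. There is $p_0<\infty$ such that, for $p_0<p<\infty$ and $f\in L^p(\Rn)$, the solution $u(X)=\int f\,d\omega^X$ satisfies $\|N_*u\|_{L^p}\le C_p\|f\|_{L^p}$ and converges to $f$ non-tangentially a.e.
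\end{thm}

\begin{proof}
We follow the method of \cite{KKoPT,KKiPT}. Fix a cube $Q_0$ and let $\omega=\omega^{X_{Q_0}}$. By Lemma \ref{bdry}(3), $\omega$ is doubling on the dyadic subcubes of $Q_0$. We claim that for a small constant $\eta$, all $m\ge1$ and all $E\subset Q_0$,
\begin{equation}\label{small}
\omega(E)\le\eta^{m+1}\omega(Q_0)\quad\Longrightarrow\quad|E|\le C|Q_0|/m .
\end{equation}
For $1\le j\le m+1$ let $\mathcal S_j$ consist of the maximal dyadic subcubes $S$ with $\omega(E\cap S)>\eta^{m+2-j}\omega(S)$, and let $\Omega_j$ be their union. These sets decrease, and they contain $E$ up to a null set. By doubling, the cubes of $\mathcal S_{j+1}$ are strictly contained in those of $\mathcal S_j$, and
\[
\omega(\Omega_{j+1}\cap S)\le C\eta\,\omega(S)\qquad\text{for }S\in\mathcal S_j .
\]
Choose two children $S^+$ and $S^-$ of each $S$, and put
\[
F=\bigcup_{j\le m}\bigcup_{S\in\mathcal S_j}(S^+\setminus\Omega_{j+1}),\qquad u(X)=\omega^X(F).
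\]
For $S\in\mathcal S_j$, the sets $F$ and $S^+$ agree in $S\setminus\Omega_{j+1}$. Let $X^\pm$ lie above the center of $S^\pm$ at height $\sigma\ell(S)$. By Lemma \ref{bdry}(1), (3) and (H),
\[
1-u(X^+)+u(X^-)\le C\sigma^\gamma+C_\sigma\eta\le\tfrac12 ,
\]
if we fix $\sigma$ and then $\eta$ small. Hence the integral of $O^2/t$ over $S\times(\sigma\ell(S)/2,2\sigma\ell(S))$ is at least $c|S|$. These regions have bounded overlap. So Proposition \ref{cme} gives $m|E|\le\sum_j|\Omega_j|\le C|Q_0|$, which is \eqref{small}.

Now apply \eqref{small} to any cube $Q\subset Q_0$, and change the pole by Lemma \ref{bdry}(3). We find that $E\subset Q$ and $|E|>|Q|/2$ imply $\omega(E)\ge c\,\omega(Q)$. By Lemma \ref{weights}, there is $q>1$ such that
\[
\fint_{Q_0}\big(|Q_0|k^{X_{Q_0}}\big)^q+\fint_{Q_0}\big|\log\big(|Q_0|k^{X_{Q_0}}\big)\big|\le C .
\]
Given $X=(x,t)$, let $Q$ have center $x$ and side $2t$. By (H), the same bounds hold for $k^X$ on $Q$. By Lemma \ref{bdry}(2),
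\[
\|k^X\|_{L^q(2^{j+1}Q\setminus2^jQ)}\le C2^{-j\gamma}(2^jt)^{-n/q'},\qquad j\ge0 .
\]
This gives (D), with a smaller $\gamma$. It also gives $N_*u\le C(\mathcal M|f|^{q'})^{1/q'}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. So we can take $p_0=q'$. Convergence at the boundary holds for $f\in C_c(\Rn)$ by Lemma \ref{bdry}(1), and in general by density.
\end{proof}

\section{Necessity of the interior conditions}\label{sec:nec}

We begin with a standard criterion for the Harnack inequality, compare \cite{BL}.

\begin{lem}\label{crit}
Suppose that there are $A\ge2$ and $c>0$ such that, for every ball $B$, there is a probability measure $\lambda$ on $AB$ with the following property. If $F$ is a closed set with $\lambda(F)\ge1/2$, or if $F=\frac12\overline B$, then the process started in $\overline B$ hits $F$ before leaving $AB$ with probability at least $c$. Then \textup{(H)} holds.
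\end{lem}

\begin{proof}
Apply the first property to the set where a solution $u$ is above, or below, the midpoint of its range on $AB$. This gives $\osc_Bu\le(1-c/2)\osc_{AB}u$. Now let $u\ge0$ be a solution in $B(X,A+2)$ with $u(X)=1$. Iterating the second property gives $\inf_{B(Y,\rho)}u\le C\rho^{-N}$ for $|Y-X|\le1$ and $\rho\le1$. Suppose that $u(Y)=\Lambda$ is large, and choose $\rho$ with $C\rho^{-N}=\Lambda/2$. Then $\osc_{B(Y,\rho)}u\ge\Lambda/2$. By the oscillation estimate there is $Y'$ with $|Y'-Y|\le C\Lambda^{-1/N}$ and $u(Y')\ge2\Lambda$. If $|Y-X|\le1/2$ and $\Lambda$ exceeds a constant, repeating this step makes $u$ unbounded in $B(X,1)$. So $u\le C$ on $B(X,1/2)$, and (H) follows by chains of balls.
\end{proof}

\begin{prop}\label{DtoH}
If $L$ satisfies \textup{(D)} in the upper and lower half-spaces, then \textup{(H)} holds.
\end{prop}

\begin{proof}
Let $Q=y+[-r,r]^n$, and let $E\subset Q$ with $|E|\ge\eta|Q|$. Let $X=(x,t)$ with $x\in Q$ and $3r\le t\le5r$. The logarithmic bound in (D) and Jensen's inequality give $\omega^X(E)\ge c_\eta$.

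Consider the box $\{|x-y|<A^2r,\ 0<t<Ar\}$, with $A$ large. If $X'$ is on its top, the $L^q$ bound in (D) gives $\omega^{X'}(Q)\le CA^{-n/q'}$. If $X'$ is on its side, the moment bound gives $\omega^{X'}(Q)\le CA^{-\gamma}$. So for $A=A(\eta)$, the process started at $X$ hits $E$ before leaving the box with probability at least $c_\eta/2$. The same holds from below, and for every horizontal hyperplane.

Given $B=B(Y,r)$, let $\lambda$ be the normalized Lebesgue measure on the copy of $Q$ lying $4r$ below $Y$. This verifies the first property in Lemma \ref{crit}. For the second, let the process descend to this copy of $Q$ and then rise to the horizontal section of $\frac12B$ through $Y$.
\end{proof}

Let $G$ be the Green function of $L$ in $\R^d_+$ with respect to $\mu$, and let $k^{*Y}$ be the Poisson kernel of $L^*$. Green's formula gives
\[
k^{*Y}(z)=a_{dd}(z)W(z)\,\partial_tG((z,t),Y)\big|_{t=0}.
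\]
The following inequality is a non-symmetric form of the Rellich estimate of \cite{JK}.

\begin{lem}\label{rellich}
Assume \textup{(H)}, and let $X=(x,r)$, $Y=(x,3r)$. Then
\[
\int_{\Rn}\frac{k^X(z)\,k^{*Y}(z)}{W(z)}\,dz\le\frac Cr\,G(X,Y).
\]
\end{lem}

\begin{proof}
Let $h>0$. By $t$-independence, $G(\cdot+he_d,Y+he_d)$ is the Green function of $\{t>-h\}$ with pole at $Y$. The strong Markov property gives
\[
G(X+he_d,Y+he_d)-G(X,Y)=\int G((z,h),Y+he_d)\,k^X(z)\,dz .
\]
By Lemma \ref{basic}(4) and (H), applied to $L$ and to $L^*$, the left side is at most $Chr^{-1}G(X,Y)$ for small $h$. Divide by $h$ and use Fatou's lemma.
\end{proof}

\begin{prop}\label{DtoEW}
Assume \textup{(H)}. If $L$ and $L^*$ both satisfy the logarithmic bound in \textup{(D)} in $\R^d_+$, then \textup{(E)} and \textup{(W)} hold.
\end{prop}

\begin{proof}
Let $Q$ be a cube with center $x$ and side $r$, and let $X$, $Y$ be as in Lemma \ref{rellich}. The means of $\log(r^nk^X)$ and $\log(r^nk^{*Y})$ over $Q$ are bounded below. So the lemma and Jensen's inequality give
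\begin{equation}\label{Glower}
G(X,Y)\ge c\,r^{1-n}\exp\Big(-\fint_Q\log W\Big).
\end{equation}
Let $\Omega=Q\times(2r,4r)$, and let $v(X')=\int_\Omega G(X',\cdot)\,d\mu$ be the mean time spent in $\Omega$. From any point of $\overline\Omega$ the process leaves the slab $\{0<t<8r\}$ in mean time at most $Cr^2$. It leaves through the bottom with probability at least $c$. Summing a geometric series, we get $v\le Cr^2$ everywhere. By (H) for $L^*$, we have $v(X)\approx G(X,Y)\,rW(Q)$. Hence \eqref{Glower} implies
\[
cr^2\le cr^2\Big(\fint_QW\Big)\exp\Big(-\fint_Q\log W\Big)\le v(X)\le Cr^2 .
\]
In particular $\fint_QW\le C\exp\fint_Q\log W$, which is (W). By Lemma \ref{bdry}(1), $v\le CA^{-\gamma}r^2$ outside $B(X,Ar)$. Therefore
\[
cr^2\le v(X)\le\E^X\tau_{B(X,Ar)}+CA^{-\gamma}r^2 .
\]
Fixing $A$ large gives (E), since $x$ and $r$ are arbitrary and $L$ is $t$-independent.
\end{proof}

We can now state the main result.

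\begin{thm}\label{main}
Let $n\ge1$, and let $L$, $W$ and $L^*$ be as in the introduction. The following are equivalent.
\begin{enumerate}
\item $L$ satisfies \textup{(H)}, \textup{(E)} and \textup{(W)}.
\item $L$ and $L^*$ satisfy \textup{(D)} in the upper and lower half-spaces.
\item $L$ and $L^*$ satisfy \textup{(D)} above and below every Lipschitz graph.
\end{enumerate}
When they hold, the Dirichlet problem for $L$ and for $L^*$ is solvable in $L^p$ in each of these domains for all large $p<\infty$, in the sense of Theorem \ref{suff}. The constants in each conclusion depend only on $n$, $\lambda_0$, the constants in the hypothesis, and the Lipschitz constant of the graph.
\end{thm}

\begin{proof}
The map $(x,t)\mapsto(x,\pm(t-\varphi(x)))$ is bi-Lipschitz and preserves $\mu$, $L_0$ and $t$-independence. Hence it preserves ellipticity and the conditions in (1). By Lemmas \ref{basic} and \ref{green}, these conditions also pass to $L^*$. So Theorem \ref{suff} shows that (1) implies (3) and the solvability. Clearly (3) implies (2). Propositions \ref{DtoH} and \ref{DtoEW} show that (2) implies (1).
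\end{proof}

\section{Applications and examples}\label{sec:app}

\subsection{Critical drifts}
A drift in $L^n(\Rn)$ is critical for $L_0$ but does not belong to $L^d(\R^d)$. We therefore reduce the three conditions to estimates in $\Rn$.

\begin{prop}\label{horiz}
Let $n\ge2$, and let $L_0$ satisfy \textup{(H)} and \textup{(E)} in $\Rn$. Suppose that for every ball $D\subset\Rn$ of radius $r$, and every starting point in $D\times\R$, the exit time $\tau$ of $\bar Z$ from $D$ satisfies
\begin{equation}\label{hyp}
\E\int_0^\tau|f(\bar Z_s)|\,ds\le Cr^2\Big(\fint_D|f|^n\Big)^{1/n}\ \text{ for all }f,\qquad \E\sup_{s\le\tau}|T_s-T_0|\le Cr .
\end{equation}
Then $L$ satisfies \textup{(H)}, \textup{(E)} and \textup{(W)}.
\end{prop}

\begin{proof}
Lemma \ref{basic}(2) and \eqref{tail} hold for $L_0$, with the same proofs. Let $B=B((y,t_0),r)$ and $D=B(y,2r)$, and start the process at $(x,t)\in\overline B$. Let $\sigma\le\tau$ be a stopping time of $\bar Z$ with $|\bar Z_\sigma-x|\ge r/16$. Conditioning on $\mathcal B$ in \eqref{split} gives $\E\sup_{s\le\tau}|U_s|\le Cr$. So for every $\eta>0$ there is $A$ such that the event
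\[
\{r^2/A\le\sigma\le Ar^2,\ \ \textstyle\sup_{s\le\tau}|U_s|\le Ar\},
\]
which is determined by $\mathcal B$, has probability at least $1-\eta$. On this event, the lower bound for the density of killed Brownian motion gives
\begin{equation}\label{gauss}
\Prob\Big(\sup_{s\le\sigma}|T_s-t_0|\le10Ar,\ T_\sigma\in I\ \Big|\ \mathcal B\Big)\ge c_\eta|I|/r
\end{equation}
for all Borel sets $I\subset(t_0-r,t_0+r)$.

Let $\lambda$ be the product of the exit distribution of $\bar Z$ from $D$, started at $y$, and the normalized length on $(t_0-r,t_0+r)$. Take $\sigma=\tau$. By \eqref{gauss} and (H) for $L_0$, a set with $\lambda(F)\ge1/2$ is hit before leaving $CAB$ with probability at least $c_\eta(c-\eta)$.

To hit $\frac12B$, take $I=(t_0-r/8,t_0+r/8)$. If $|x-y|<3r/8$, let $\sigma$ be the exit time from $B(x,r/16)$. Otherwise let $\sigma$ be the smaller of $\tau$ and the hitting time of $\overline B(y,r/4)$. In both cases $|\bar Z_\sigma-y|\le7r/16$ with probability at least $c$, and \eqref{gauss} applies. Fixing $\eta$ small, we obtain (H) from Lemma \ref{crit}.

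With probability at least $1/2$ we have $\tau\ge cr^2$ and $\sup_{s\le\tau}|T_s-T_0|\le Cr$. This gives (E). Finally, let $E\subset B(y,r/2)$. Apply \eqref{hyp} to $f=\mathbf 1_E$ on $B(y,4r)$ and use \eqref{gbound}. We get $W(E)\le C(|E|/r^n)^{1/n}W(B(y,r/2))$, which is (W).
\end{proof}

\begin{cor}\label{drift}
The conditions of Theorem \ref{main} hold in each of the following cases, with constants depending only on $n$, $\lambda_0$ and $\Lambda_0$.
\begin{enumerate}
\item $n\ge2$, $L=a(x):D^2+b(x)\cdot\nabla$, and $\|b\|_{L^n(\Rn)}\le\Lambda_0$.
\item $n\ge3$, $L=\divg(A(x)\nabla)+b(x)\cdot\nabla$, where $A=a+A^a$ with $A^a$ anti-symmetric, and $\|A^a\|_{BMO(\Rn)}+\|b\|_{L^n(\Rn)}\le\Lambda_0$.
\end{enumerate}
\end{cor}

\begin{proof}
We verify the hypotheses of Proposition \ref{horiz}, using a device from \cite{Sa}. Given $\eps>0$, divide a spherical shell in $\Rn$ into $C(\eps,\Lambda_0)$ concentric shells of equal width. On one of them $\|b\|_{L^n}\le\eps$. By Harnack chains along its middle sphere and the maximum principle, it suffices to prove (H) for $L_0$ on balls $D$ with $\|b\|_{L^n(4D)}\le\eps$. The same is true for (E), since the process has to cross this sphere.

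\textbf{Case 1.} The first bound in \eqref{hyp} is Aleksandrov's estimate \cite[Theorem 9.1]{GT}, whose constant depends on $b$ only through $\|b\|_{L^n}$. It gives $\E\tau\le Cr^2$ and $\E\int_0^\tau|b|\le Cr\|b\|_{L^n(D)}$. The second bound follows by Doob's inequality. The Harnack inequality for $L_0$, with a constant depending on $n$, $\lambda_0$ and $\|b\|_{L^n}$, is proved in \cite{Sa}. It\^o's formula for $|\bar Z_s-\bar Z_0|^2$ gives $r^2\le C\E\tau+C\eps r^2$ from the center of $D$, which is (E).

\textbf{Case 2.} Lemma \ref{divform} gives (H) for $L_0$ and the first bound in \eqref{hyp}. Let $L_0v=-1$ in $D$, with $v=0$ on $\partial D$. Testing with $v$ gives $\|\nabla v\|_2^2\le C\int v$. Testing with a smooth bump function, after subtracting from $A^a$ its mean on $D$, gives $r^n\le Cr^{n/2-1}\|\nabla v\|_2$. So $\fint_Dv\ge cr^2$, while $v\le Cr^2$. The mean exit time from $4D$ is a supersolution that dominates $v$. Thus (E) follows from the weak Harnack inequality in Lemma \ref{divform}.

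It remains to control $T$. We have $Lt=\divg_x\mathbf c+b_d$, where $\mathbf c$ is $(A_{id})_{i\le n}$ minus its mean on $D$. By the John--Nirenberg inequality, $\fint_D|\mathbf c|^{2n}\le C$. Let $L_0\chi=-\divg\mathbf c$ in $D$, with $\chi=0$ on $\partial D$. By Lemma \ref{divform}, $|\chi|\le Cr$. Expanding $L_0(\chi^2)$ gives
\[
\Gamma(\chi)\le L_0(\chi^2)+2\divg(\chi\mathbf c)+C|\mathbf c|^2 .
\]
Applying the Green operator of $D$ and Lemma \ref{divform} once more, we get $\E\int_0^\tau\Gamma(\chi)\le Cr^2$. So $T_s+\chi(\bar Z_s)-\int_0^sb_d$, stopped at $\tau$, is a martingale whose quadratic variation has mean at most $Cr^2$. Since $\E\int_0^\tau|b_d|\le Cr$, the second bound in \eqref{hyp} follows.
\end{proof}

When $b=0$ in Case 2, we have $W=1$, and the arguments for (H) and (E) can be run directly in $\R^d$ for any $n\ge1$. This recovers the $A_\infty$ theorems of \cite{HKMP,HLMP2}.

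\subsection{The Harnack inequality is not enough}
The examples below are built by repeated homogenization, an idea used for shear flows in \cite{BO}.

\begin{thm}\label{examples}
There are two sequences of operators $L_j=\Delta+b_j(x)\cdot\nabla$ on $\R^3$, with $b_j$ smooth and $\mathbb Z^2$-periodic, that satisfy \textup{(H)} uniformly in $j$ and have the following properties.
\begin{enumerate}
\item For the first, \textup{(E)} holds uniformly and \textup{(W)} does not.
\item For the second, $\divg b_j=0$, so that $W=1$, and \textup{(E)} does not hold uniformly.
\end{enumerate}
In neither case does \textup{(D)} hold uniformly for both $L_j$ and $L_j^*$ in $\R^3_+$.
\end{thm}

\begin{proof}
\underline{The cells.} Let $\sigma(x)=\frac14(\cos2\pi x_1+\cos2\pi x_2)$. We choose periodic matrices $wI+s$, with $w>0$ of mean $1$ and $s$ anti-symmetric, that are equivariant under the rotation by $\pi/2$ about the $t$-axis. The symmetric part of the homogenized matrix is then $\operatorname{diag}(\Lambda,\Lambda,\Lambda_3)$. Its quadratic form is $\int_{[0,1]^2}w|\xi+\nabla\chi_\xi|^2$, where $\chi_\xi$ is the corrector.

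For (1) take $w=1+(1-\tau)\sigma$, $s_{12}=\tau\sigma$ and $s_{13}=s_{23}=0$. Then $\Lambda_3=1$. We have $\Lambda<1$ at $\tau=0$ and $\Lambda>1$ at $\tau=1$. Choose $\tau\in(0,1)$ with $\Lambda=1$.

For (2) take $w=1$, $s_{12}=\sigma$ and $s_{i3}=\tau\partial_i\sigma$ for $i=1,2$. Then $\Lambda>1$ does not depend on $\tau$. Also $\chi_{e_3}=-\tau\sigma$, so $\Lambda_3=1+\tau^2\int_{[0,1]^2}|\nabla\sigma|^2$. Choose $\tau$ with $\Lambda_3=\Lambda$.

In both cases we subtract a constant from $s$, so that the homogenized matrix is exactly $\Lambda I$.

\underline{The iteration.} Put $w_0=1$, $S_0=0$, and
\[
w_{j+1}(x)=\Lambda^{-1}w_j(x)\,w(x/\eps),\qquad S_{j+1}(x)=S_j(x)+\Lambda^{-1}w_j(x)\,s(x/\eps),
\]
where $1/\eps=1/\eps_{j+1}$ is a large integer. Let $A_j=w_jI+S_j$ and $L_j=w_j^{-1}\divg(A_j\nabla)$. This operator has the required form, and $W=w_j$.

There is $r_j>0$, independent of $\eps$, with the following property. On a ball of radius $r\le r_j$ centered above $x_0$, the matrix $(A_{j+1}-S_j(x_0))/w_j(x_0)$ is bounded and elliptic with absolute constants, and $w_{j+1}\approx w_j(x_0)$. So on such balls $L_{j+1}$ satisfies (H) and (E) with absolute constants.

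Now take any sequence $\eps\to0$ and any sequence of balls of radii at least $r_j$, and rescale the balls to unit size. A constant anti-symmetric matrix does not affect the cell problem. Hence homogenizing $A_{j+1}$ in the variable $x/\eps$ gives $A_j$. It follows that, along a subsequence, the rescaled $A_{j+1}$ and $A_j$ have the same $H$-limit. This is locally periodic homogenization if the radii stay bounded, and reiterated homogenization if they tend to infinity \cite{BLP,AB}. Likewise the rescaled $w_{j+1}$ and $\Lambda^{-1}w_j$ have the same weak limit. The ellipticity constants depend on $j$ but not on $\eps$, so solutions converge locally uniformly by the De Giorgi--Nash theorem.

We can therefore choose $\eps_{j+1}$ so small that, on all balls of radius at least $r_j$, the Harnack constant of $L_{j+1}$ exceeds that of $L_j$ by at most $2^{-j}$. We can also arrange that the mean exit time from the center of each such ball is $\Lambda^{-1}$ times that of $L_j$, up to a factor $1\pm4^{-j-1}$. Then (H) is uniform in both cases.

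In case (1), (E) is uniform too. The means of $w_j$ over the period can be kept above $1/2$, while the mean of $\log w_j$ equals $j\int_{[0,1]^2}\log w$ and tends to $-\infty$. So (W) is not uniform. In case (2), $w_j$ is constant, and the mean exit time from the center of the unit ball is at most $C\Lambda^{-j}$. The last assertion follows from Proposition \ref{DtoEW}.
\end{proof}

\appendix
\section{Auxiliary results}

Here we record the standard facts used above. For the first lemma see \cite[Chapter V]{St}. Its second part holds because, by the John--Nirenberg argument, either condition makes $\sum e_Q\mathbf 1_Q$ exponentially integrable.

\begin{lem}\label{weights}
\textup{(1)} The following conditions on a weight $W$, imposed on all cubes $Q$ or on all subcubes of a given cube, are quantitatively equivalent and define $A_\infty$:
\begin{itemize}
\item a reverse H\"older inequality holds;
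\item $\fint_QW\le C\exp\fint_Q\log W$;
\item $W(E)\ge cW(Q)$ whenever $E\subset Q$ and $|E|>|Q|/2$.
\end{itemize}
They imply that $W$ is doubling and that $\log W\in BMO$.

\textup{(2)} Let $W\in A_\infty$, and let $e_Q\ge0$ be indexed by the dyadic cubes. Then $\sum_{Q\subset Q_0}e_Q|Q|\le C|Q_0|$ for all $Q_0$ if and only if $\sum_{Q\subset Q_0}e_QW(Q)\le C'W(Q_0)$ for all $Q_0$.
\end{lem}

\begin{lem}\label{exp}
If $\int\theta m=0$, then $\int\theta|m|\le C\int\theta|\nabla m|$.
\end{lem}

This follows from the Poincar\'e inequality on a ball and integration along rays, since $\int_u^\infty e^{-v}v^{n-1}dv\le Ce^{-u}u^{n-1}$ for $u\ge1$.

\begin{lem}[Carleson estimate, \cite{CFMS}]\label{cfms}
Assume \textup{(H)}. Let $u\ge0$ be a solution in $\R^d_+$ that vanishes continuously on $2Q$. Then $u\le Cu(X_Q)$ on $Q\times(0,\ell(Q))$.
\end{lem}

The proof in \cite{CFMS} uses only Harnack chains and the decay of solutions at the boundary, which is Lemma \ref{bdry}(1).

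\begin{lem}\label{divform}
Let $n\ge3$, let $L_0=\divg(A\nabla)+b\cdot\nabla$ on $\Rn$ obey the bounds in Corollary \ref{drift}\textup{(2)}, and let $D$ be a ball of radius $r$.
\begin{enumerate}
\item If $-L_0u=f+\divg F$ in $D$ and $u=0$ on $\partial D$, then
\[
|u|\le Cr^2\Big(\fint_D|f|^n\Big)^{1/n}+Cr\Big(\fint_D|F|^{2n}\Big)^{1/2n}.
\]
\item There are $\eps,p_1>0$ such that, if $\|b\|_{L^n(4D)}\le\eps$, then nonnegative supersolutions in $4D$ satisfy $(\fint_Du^{p_1})^{1/p_1}\le C\inf_Du$, and nonnegative solutions satisfy $\sup_Du\le C\inf_Du$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We use the slicing argument of \cite{BM}. Given $k>0$, divide $(k,\infty)$ into at most $C$ intervals $I_j$, numbered from the top, so that $b$ has small $L^n$ norm on each set $\{u\in I_j,\ \nabla u\ne0\}$. Test the equation with $v_j=|I_j\cap(-\infty,u)|$. The matrix $A^a$ drops out, and Sobolev's inequality gives
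\[
\|\nabla v_j\|_2\le\tfrac12\sum_{i\le j}\|\nabla v_i\|_2+C\|F\|_{L^2(\{u>k\})}+C\|f\|_{L^{2n/(n+2)}(\{u>k\})}.
\]
By induction on $j$, the last two norms bound $\|\nabla(u-k)_+\|_2$ up to a constant. Stampacchia's iteration completes the proof.

(2) For $b=0$ see \cite{SSSZ,LP}. Let $\Theta=1+|A^a-\fint_{4D}A^a|^2$, whose $L^p$ means on $4D$ are bounded for all $p<\infty$. Moser's method needs only the inequalities
\[
\int\eta^2|\nabla u^p|^2\le C\int\Theta|\nabla\eta|^2u^{2p},\qquad\int\eta^2|\nabla\log u|^2\le C\int\Theta|\nabla\eta|^2 ,
\]
for $|p|\ge1$, with $p\le-1$ in the case of supersolutions. They come from testing with $\eta^2u^{2p-1}$ and $\eta^2u^{-1}$. The drift adds at most $C\eps\|\eta\nabla u^p\|_2\|\nabla(\eta u^p)\|_2$ to the first and $C\eps\|\eta\nabla\log u\|_2\|\nabla\eta\|_2$ to the second. These terms are absorbed.
\end{proof}

\end{document}
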